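# The Ax–Katz theorem over all finite rings, with the optimal growth rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Ax–Katz theorem holds verbatim over every finite commutative ring, and up to rounding over every finite ring. For every finite ring and all degree bounds, we then determine the optimal $p$-adic divisibility of the number of solutions, up to an additive constant independent of the number of variables. The answer is given by linear programs over chains of ideals. We also characterize the optimal growth rate for maps of bounded functional degree between arbitrary finite abelian $p$-groups.

## 1. Introduction

Fix a prime $p$ and positive integers $d_1,\dots,d_r$. Put $d=\max d_j$ and $D=\sum d_j$. Let $v$ be the valuation of $\overline{\mathbb Q}_p$ with $v(p)=1$, and let $\mathcal O$ be its valuation ring. Put $\mathbb T=\mathbb Q_p/\mathbb Z_p$, fix an injective character $e:\mathbb T\to\mathcal O^\times$, and let $\zeta=e(1/p)$. For a finite abelian $p$-group $M$, write $\ell(M)=\log_p|M|$ and $\widehat M=\operatorname{Hom}(M,\mathbb T)$.

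Let $R$ be a finite ring with $1$. It is the product of its primary parts, so we assume that $|R|$ is a power of $p$. A polynomial of degree at most $k$ is a sum of words $a_0x_{i_1}a_1\cdots x_{i_h}a_h$ with $h\le k$ and coefficients in $R$. Let $Z\subseteq R^n$ be the set of common zeros of polynomials $f_1,\dots,f_r$ with $\deg f_j\le d_j$. The Ax–Katz problem asks for
$$\mu_R(n)=\min_{f_1,\dots,f_r}v(\#Z).$$

### Previous results

For $R=\mathbb F_q$ and $n>D$, Ax [Ax] and N. Katz [KaN] proved that $q^{\lceil (n-D)/d\rceil}$ divides $\#Z$, and this is sharp. Marshall–Ramage [MR] (for $r=1$) and D. Katz [KaD] solved the problem for commutative principal ideal rings.

For arbitrary $R$, Aichinger and Moosbauer [AM] proved that $p\mid\#Z$ when $n>D$. They used the *functional degree*: a map between abelian groups has functional degree at most $k$ if all its $(k+1)$-fold differences vanish. Clark and Schauz determined the largest possible functional degree [CS1] and used it to prove Ax–Katz type theorems for groups [CS2, CS3].

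To my knowledge, theirs is the best general bound. If $(R,+)\cong\bigoplus_i\mathbb Z/p^{\alpha_i}$, $\alpha=\max\alpha_i$ and $n>D$, it gives
$$\mu_R(n)\ge c(R)\,\frac{n-D}{d},\qquad c(R)=\sum_i\frac{p^{\alpha_i}-1}{(p-1)p^{\alpha-1}}.\tag{1}$$
Here $c(R)<\ell(R)$ unless $pR=0$. Grynkiewicz [Gr] and Cao–Wan [CW] treat the different problem in which the variables range over lifts of the residue field.

### New results

For commutative $R$, put
$$\kappa(R)=\max_{I\text{ an ideal}}\bigl(\ell(I)+\ell(\operatorname{Ann}I)\bigr)\ge\ell(R).$$

**Theorem A.**

1. For every $R$, we have $v(\#Z)\ge\ell(R)(n-D)/d$.
2. If $R$ is commutative and $n>D$, then $|R|^{\lceil (n-D)/d\rceil}$ divides $\#Z$.
3. If $R$ is commutative, local and not a field, then $v(\#Z)\ge(n-r)\kappa(R)/2$, whatever the degrees.

Over a full matrix ring over $\mathbb F_p$, polynomials of degree at most $k$ realize all maps of degree at most $k$ in the matrix entries. The sharpness of Ax–Katz therefore shows that part 1, rounded up, is exact for these rings. In particular, part 2 needs commutativity.

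A *filtration* of $M$ is a decreasing, left-continuous family of subgroups $M^t$, $t\in\mathbb R$, with $M^t=M$ for $t\le0$ and $M^t=0$ for $t>1$. Its *mass* is $\int_0^1\ell(M^t)\,dt$.

**Theorem B.** For $\chi=(\chi_1,\dots,\chi_r)\in\widehat R^{\,r}$, let $\tau_\chi$ be the largest mass of a filtration of $R$ by two-sided ideals $I^t$ such that, for each $j$,
$$\chi_j\bigl(I^{t_1}\cdots I^{t_{d_j}}\bigr)=0\quad\text{whenever }t_1+\dots+t_{d_j}>1.$$
Put $\sigma=\min_\chi\tau_\chi$. Then $\sigma$ is rational, and there is a constant $C$ such that for all $n$,
$$\sigma n-r\ell(R)\le\mu_R(n)\le\sigma n+C.$$

Section 7 evaluates $\sigma$ for commutative local rings. For example, if $R$ is Gorenstein and not a field, and all $d_j\ge2$, then $\sigma=\ell(R)/2$. By comparison, the coefficient of $n$ in (1) tends to $0$ as $d$ grows.

The third theorem concerns the general problem of [CS3]. Let $A,B_1,\dots,B_r$ be finite abelian $p$-groups. Let $\mu(n)$ be the least value of $v(\#Z)$ over all maps $f_j:A^n\to B_j$ of functional degree at most $d_j$.

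An *order* on a finite set $X$ is a unital $\mathcal O$-subalgebra $H\subseteq\overline{\mathbb Q}_p^{\,X}$ that is free of rank $|X|$. We regard $H^{\otimes k}$ as a ring of functions on $X^k$. Put $\operatorname{Tr}h=\sum_xh(x)$ and $v(\operatorname{Tr}H)=\min_{h\in H}v(\operatorname{Tr}h)$.

**Theorem C.** For $\chi\in\prod_j\widehat B_j$, let $\rho_\chi$ be the supremum of $v(\operatorname{Tr}H)$ over the orders $H$ on $A$ such that $e(\chi_j\circ f)\in H^{\otimes d_j}$ for every $j$ and every $f:A^{d_j}\to B_j$ of functional degree at most $d_j$. This supremum is attained, rational and computable, and
$$\mu(n)=n\min_\chi\rho_\chi+O(1).$$

For one equation of degree $2\le d<p$ we obtain a closed formula. For $A=B_1=\mathbb Z/p^\alpha$ with $\alpha\ge2$ the rate is $\alpha/2$, while [CS3] gives a rate below $2/d$.

We do not determine the bounded terms in Theorems B and C, and we give no closed formula in Theorem C for $d\ge p$.

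## 2. A filtered Ax–Katz inequality

A *$k$-form* on $M$ is a multi-additive map $T:M^k\to\mathbb T$, where $k\ge1$. A filtration is *admissible* for $T$ if
$$T(M^{t_1},\dots,M^{t_k})=0\quad\text{whenever }t_1+\dots+t_k>1.$$
This is automatic for $k=1$.

The *weights* of a filtration form the multiset in which $t$ has multiplicity $\ell(M^t/M^{>t})$. Their sum is the mass. For a subgroup $Q$, the weights of $M$ are those of the induced filtrations on $Q$ and $M/Q$, taken together. The weight of an element $x\ne0$ is the largest $t$ with $x\in M^t$.

For a $\mathbb T$-valued function $f$ on a finite set, put $S(f)=\sum_xe(f(x))$.

**Proposition 2.1.** Let $f(x)=c+\sum_iT_i(x,\dots,x)$, where the $T_i$ are forms on $M$. If a filtration is admissible for every $T_i$, then $v(S(f))$ is at least its mass.

*Proof.* We use induction on $|M|$.

*Case 1: $pM=0$.* This case is known; compare [AS]. We use Wilson's argument [Wi]. Choose a basis adapted to the filtration, with weights $w_i$. In coordinates $0\le x_i<p$ we have $e(f-c)=\zeta^{F}$. Here $F$ is a polynomial with nonnegative integer coefficients, of weighted degree at most $1$. Expand
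$$\zeta^F=\sum_j(\zeta-1)^j\binom Fj.$$
The integer-valued polynomial $\binom Fj$ is an integer combination of products $\prod_i\binom{x_i}{k_i}$ with $\sum w_ik_i\le j$. The sum $\sum_{x=0}^{p-1}\binom xk=\binom p{k+1}$ is divisible by $p$ unless $k=p-1$. So each term of $S(f)$ has valuation at least
$$\frac j{p-1}+\#\{i:k_i\ne p-1\}\ge\sum_iw_i.$$

*Case 2: some weight is $0$.* The proper subgroup $M^{>0}$ has the same mass as $M$. On each of its cosets, expand $f(x_0+y)$ by multi-additivity. The induced filtration is admissible for the resulting forms in $y$. Apply induction to each coset.

*Case 3: all weights are positive and some weight is $1$.* Let $J$ be the member of the filtration at $t=1$. Each $T_i$ of arity at least $2$ vanishes when one argument lies in $J$. Hence $f(x+y)=f(x)+\lambda(y)$ for $y\in J$, where $\lambda$ is the sum of the $1$-forms among the $T_i$.

If $\lambda|_J\ne0$, then $S(f)=0$. Otherwise $f$ descends to $M/J$. This divides $S(f)$ by $|J|$ and lowers the mass by $\ell(J)$, so induction applies.

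*Case 4: all weights lie in $(0,1)$ and $pM\ne0$.* We deform the filtration without changing its mass. Let $p^s$ be the exponent of $M$, and put $P=p^{s-1}M$ and $Q=\ker p^{s-1}$. Then $0\ne P\subseteq Q$ and $|P|=|M/Q|$. Every form vanishes when one argument lies in $P$ and another lies in $Q$. For $\varepsilon>0$ define
$$M_\varepsilon^t=M^{t+\varepsilon}+(Q\cap M^t)+(P\cap M^{t-\varepsilon}).$$
By the modular law, this shifts the weights of $M/Q$, $Q/P$ and $P$ by $-\varepsilon$, $0$ and $\varepsilon$ respectively. Their sum is unchanged. Choose the least $\varepsilon$ for which some weight reaches $0$ or $1$.

We check admissibility for a form $T=T_i$ of arity $k\ge2$. It suffices to take each argument $x_j$ in one of the three summands of $M_\varepsilon^{t_j}$. Put $u_j=-1,0,1$ for the first, second and third summand, so that $x_j\in M^{t_j-\varepsilon u_j}$.

Suppose $T(x_1,\dots,x_k)\ne0$. If one $u_j$ equals $1$, all the others equal $-1$. Thus $\sum u_j\le0$ in every case, and $\sum t_j\le1+\varepsilon\sum u_j\le1$. So the new filtration is admissible, and Case 2 or Case 3 applies to it. ∎

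For maps $f_j$ from a finite set to groups $B_j$, orthogonality of characters gives
$$\#Z\cdot\prod_j|B_j|=\sum_{\chi\in\prod\widehat B_j}S\Bigl(\sum_j\chi_j\circ f_j\Bigr).\tag{2}$$

Call $f:A\to B$ *classical of degree at most $k$* if it is a constant plus a sum of diagonals of multi-additive maps $A^h\to B$ with $h\le k$.

**Corollary 2.2.** If each $f_j:A\to B_j$ is classical of degree at most $d_j$, then
$$v(\#Z)\ge\frac{\ell(A)-\sum_jd_j\ell(B_j)}d.$$

*Proof.* The right side of (2) is a single exponential sum on $A\oplus\bigoplus_j\widehat B_j$. Give $A$ the weight $1/d$ and $\widehat B_j$ the weight $1-d_j/d$. The direct sum filtration is admissible for the forms $\chi_j(T(x^{(1)},\dots,x^{(h)}))$ with $0\le h\le d_j$. Apply Proposition 2.1 and subtract $\sum\ell(B_j)$. ∎

Taking $A=R^n$ and $B_j=R$ proves part 1 of Theorem A. This argument needs neither a unit nor associativity.

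## 3. Orthogonal pairs and commutative rings

Fix a set of $2$-forms on $M$ that is closed under interchanging the two arguments. Call two subgroups *orthogonal* if all these forms vanish on their product. Write $U^\perp$ for the largest subgroup orthogonal to $U$. The next lemma is a measuring argument in the style of Chermak and Delgado [CD].

**Lemma 3.1.** Among the orthogonal pairs $(J,K)$ that maximize $|J||K|$, there is one with the following properties.

- $J\subseteq K$, $J=K^\perp$ and $K=J^\perp$.
- We have $aK\subseteq J$ for every nilpotent endomorphism $a$ of $M$ that preserves $J$ and $K$ and satisfies $T(ax,y)=T(x,ay)$ for all the given forms. In particular, $pK\subseteq J$.

*Proof.* If $(J,K)$ is a maximizing pair, so is $(J\cap K,J+K)$. Choose a maximizing pair with $J\subseteq K$ and $|J|$ as large as possible. Maximality of the product gives $J=K^\perp$ and $K=J^\perp$.

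Suppose $aK\not\subseteq J$. After replacing $a$ by a power, we may also assume that $a^2K\subseteq J$. Put
$$J'=J+aK,\qquad K'=\{x\in K:ax\in J\}.$$
Then $J\subsetneq J'\subseteq K'$, the pair $(J',K')$ is orthogonal, and $a$ induces an isomorphism $K/K'\cong J'/J$. This contradicts the choice of $J$. ∎

Let $(R,\mathfrak m)$ be commutative, local and not a field. Apply the lemma to the forms $\chi(xy)$, $\chi\in\widehat R$. Then $J$ and $K$ are annihilators, hence ideals, and $\mathfrak mK\subseteq J$. If $K=R$, then $J=0$ and so $\mathfrak m=0$, which is excluded. Thus $K\subseteq\mathfrak m$, and
$$K^2\subseteq J\subseteq K,\qquad JK=0,\qquad\ell(J)+\ell(K)=\kappa(R).\tag{3}$$

*Proof of Theorem A, part 3.* Filter $R$ by $K$ for $0<t\le\frac12$ and by $J$ for $\frac12<t\le1$. On the same two intervals, filter $\widehat R$ by the characters trivial on $J$ and on $K$, respectively. The masses are $\kappa(R)/2$ and $\ell(R)-\kappa(R)/2$.

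Suppose $\chi(ax_1\cdots x_k)\ne0$, and let $s$ be the total weight of the $x_i$. By (3), $s\le1$. If $s=1$, the product lies in $J$, so $\chi$ has weight $0$. If $s=\frac12$, the product lies in $K$, so $\chi$ has weight at most $\frac12$.

The direct sum filtration on $R^n\oplus\widehat R^{\,r}$ is therefore admissible for the sum in (2). Proposition 2.1 gives
$$v(\#Z)+r\ell(R)\ge n\,\frac{\kappa(R)}2+r\Bigl(\ell(R)-\frac{\kappa(R)}2\Bigr).\qquad∎$$

*Proof of Theorem A, part 2.* Both $|R|$ and $\#Z$ are multiplicative over the local factors of $R$, so assume that $R$ is local. For fields, use the Ax–Katz theorem. For $d=1$, use part 1. In the remaining case, $D\ge d+r-1$ gives
$$\Bigl\lceil\frac{n-D}d\Bigr\rceil\le\frac{n-r}d\le\frac{n-r}2,$$
and part 3 applies. ∎

## 4. A lemma from invariant theory

Let $\mathbb F=\overline{\mathbb F}_p$, let $E$ be an $\mathbb F$-space of dimension $m\ge1$, and put $G=\mathrm{GL}(E)$. All modules are finite-dimensional and rational. We use four standard facts.

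- **(I1)** If the closure of an orbit $Gy$ in a module meets a closed $G$-stable set, then $\lim_{s\to0}\lambda(s)y$ lies in that set for some one-parameter subgroup $\lambda$. If all data are defined over $\mathbb F_p$, then $\lambda$ can be chosen over $\mathbb F_p$ [Ke].
- **(I2)** Invariant polynomials separate disjoint closed $G$-stable subsets of a module. This follows from Haboush's theorem [Ha].
- **(I3)** Every $G$-map between tensor products of copies of $E$ and $E^*$ is a linear combination of contraction patterns. In particular, a $G$-map $E^{\otimes i}\to E^{\otimes j}$ is zero if $i\ne j$, and is a linear combination of permutations if $i=j$ [DP].
- **(I4)** For $q$ a power of $p$, the Steinberg module $\mathrm{St}_q$, with highest weight $\omega_q=(q-1)(m-1,\dots,1,0)$, is simple. It is both the Weyl module and the induced module of that weight. Moreover $\operatorname{Ext}^1_G$ vanishes from a Weyl module to any module filtered by induced modules [Jan, II.3.18, II.4.13].

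In characteristic $p$, a nonzero invariant polynomial need not give a nonzero complete contraction of tensors. The next lemma repairs this by carrying one auxiliary tensor $z$, which can be reused indefinitely. The use of Steinberg modules follows Haboush.

**Lemma 4.1.** Let $Y$ be a $G$-module and $\xi\in Y$. Suppose a linear functional $\varphi$ satisfies $\varphi(g\xi)=1$ for all $g\in G$. Then there are $b\ge0$, a nonzero $z\in E^{\otimes b}$, and a $G$-map
$$\theta:Y\otimes E^{\otimes b}\to E^{\otimes b}\quad\text{with}\quad\theta(\xi\otimes z)=z.$$

*Proof.* Let $Y_0$ be the span of $G\xi$. Then $\varphi:Y_0\to\mathbb F$ is a $G$-map.

Choose $q$ so large that adding $\omega_q$ to any weight of $(Y/Y_0)^*$ gives a dominant weight. By the tensor identity and Kempf's vanishing theorem [Jan, I.3.6, II.4.5], the module $(Y/Y_0)^*\otimes\mathrm{St}_q$ is filtered by induced modules. By (I4),
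$$\operatorname{Ext}^1_G\bigl((Y/Y_0)\otimes\mathrm{St}_q,\mathrm{St}_q\bigr)=0.$$
So $\varphi\otimes1:Y_0\otimes\mathrm{St}_q\to\mathrm{St}_q$ extends to a $G$-map on $Y\otimes\mathrm{St}_q$.

It now suffices to show that $\mathrm{St}_q$ is a direct summand of $E^{\otimes b}$ for $b=|\omega_q|$, since then any nonzero $z\in\mathrm{St}_q$ will do. Give $E^{\otimes b}$ the bilinear form for which the standard monomial basis is orthonormal. The partition $\omega_q$ has distinct parts, so some two polytabloids of this shape have nonzero inner product [Jam, Theorem 11.1].

Viewed in $E^{\otimes b}$, these polytabloids are highest weight vectors of weight $\omega_q$. Each therefore generates a copy of $\mathrm{St}_q$. The orthogonal complement of the second copy is a submodule, because $G$ is closed under transposition. By simplicity and a dimension count, it is a complement to the first copy. ∎

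## 5. The filtered inequality is sharp

A *system* $L$ on $M$ consists of groups $L_k$ of $k$-forms, for $k\ge1$, which vanish for large $k$. We require closure under permuting arguments and, for $k\ge2$, under fixing one argument.

Let $L[n]$ be the group of functions on $M^n$ generated by the constants and the functions $T(x_{i_1},\dots,x_{i_k})$ with $T\in L_k$. Indices may repeat.

Let $\tau(L)$ be the largest mass of a filtration that is admissible for all forms in $L$. For each of the finitely many composition series of $M$, the admissible choices of weights form a rational polytope. So the maximum exists and is rational. It is analogous to Derksen's $G$-stable rank [De].

**Theorem 5.1.** For every system $L$ there is a constant $C$ such that, for all $n$,
$$n\tau(L)\le\min_{f\in L[n]}v(S(f))\le n\tau(L)+C.$$

The lower bound is Proposition 2.1, applied to the product filtration on $M^n$. For the upper bound we begin with vector spaces, identifying $\mathbb F_p$ with $p^{-1}\mathbb Z/\mathbb Z$.

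### 5.1. Vector spaces

**Proposition 5.2.** Let $L$ be a system on an $\mathbb F_p$-space $V$ of dimension $m$, with $L_1=V^*$. There are integers $C$ and $w$ such that for every $n\ge m$ one can find functions $f_1,\dots,f_N:V^n\to\mathbb F_p$, each of the shape $T(x_{i_1},\dots,x_{i_h})$ with $T\in L_h$, satisfying:

1. $N\le(p-1)\tau(L)n+C$.
2. $\sum_{x\in V^n}f_1(x)\cdots f_N(x)\ne0$ in $\mathbb F_p$.
3. For every integer $t$, at most $w$ indices $j\le t$ occur in some $f_i$ together with an index greater than $t$.

*Proof.* If $V=0$, take $N=0$. Otherwise $\tau(L)>0$, and we write $\tau(L)=k/a$ with positive integers $k$ and $a$. Put $E=V^*\otimes\mathbb F$. Let $u$ be the tuple consisting of the scalar $1$ and all nonzero forms in $L$. It lies in a direct sum $U$ of tensor powers of $E$. Let $\det$ be a nonzero alternating $m$-form on $V$, and put
$$y=u^{\otimes k}\otimes{\det}^{-a}\in U^{\otimes k}\otimes(\Lambda^mE)^{\otimes(-a)}.$$

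*Step 1: $0$ is not in the closure of $Gy$.* Suppose it is. By (I1) there is a basis of $V^*$, with integer weights $w_1,\dots,w_m$, such that
$$kW<a\sum_iw_i,$$
where $W$ is the largest weight of a monomial occurring in $u$. Since $u$ contains $1$ and all nonzero linear forms, we have $W\ge0$ and $W\ge w_i$ for all $i$. It follows that $\sum w_i>0$, and so $W>0$.

Give the dual basis vectors of $V$ the weights $\max(w_i,0)/W$. The resulting filtration is admissible. Indeed, suppose a form in $L$ is nonzero on a tuple of basis vectors, and fix those arguments for which $w_i\le0$. The remaining arguments index a monomial occurring in $u$, so their $w_i$ sum to at most $W$.

The mass of this filtration is at least $\sum w_i/W>k/a=\tau(L)$, a contradiction.

*Step 2: a tensor identity.* By (I2), some homogeneous invariant polynomial of degree $s\ge1$ takes the value $1$ at $y$. Write it as a linear functional of the $s$-th tensor power of its argument. Apply Lemma 4.1 to $\xi=y^{\otimes s}$, and replace $(k,a)$ by $(sk,sa)$. We obtain $z\ne0$ and a $G$-map
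$$U^{\otimes k}\otimes E^{\otimes b}\to(\Lambda^mE)^{\otimes a}\otimes E^{\otimes b}\subseteq E^{\otimes(am+b)}$$
that sends $u^{\otimes k}\otimes z$ to $\det^{\otimes a}\otimes z$. By (I3), this is an identity of multilinear forms:
$$\underbrace{\det(\cdots)\cdots\det(\cdots)}_{a}\;z(\cdots)=\sum c\;T_1(\cdots)\cdots T_k(\cdots)\;z(\cdots).\tag{4}$$
In each term, $c\in\mathbb F$ and each $T_i$ is $1$ or a form in $L$. The arguments in each term are a rearrangement of those on the left.

*Step 3: a polynomial with nonzero sum.* We use a product of consecutive minors, familiar from Frobenius splitting:
$$P=\prod_{j=1}^{n-m+1}\det(x_j,\dots,x_{j+m-1})^{p-1}.$$
For a diagonal term order, its leading monomial is $\prod_j\prod_{i=1}^mx_{j+i-1,\,i}^{\,p-1}$. This divides $\prod_{j=1}^n\prod_{i=1}^mx_{j,i}^{\,p-1}$. Let $Q$ be the quotient, a monomial of degree $(p-1)m(m-1)$.

The polynomial $PQ$ is homogeneous of degree $(p-1)mn$. The only monomial of that degree with nonzero sum over $\mathbb F_p^{mn}$ is $\prod x_{j,i}^{\,p-1}$, and it occurs in $PQ$. Hence $\sum_{V^n}PQ\ne0$.

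*Step 4: iterating (4).* Multiply $PQ$ by a nonzero value $z(c_1,\dots,c_b)$ with $c_i\in V$. List the $(p-1)(n-m+1)$ determinants in $P$ by increasing $j$, and divide the list into batches of $a$.

Apply (4) to the batches one after another, each time using the copy of $z$ left by the previous step. Finally, expand the last copy of $z$, the fewer than $a$ leftover determinants, and $Q$ into products of coordinate functions.

This writes a nonzero multiple of $PQ$ as a linear combination of products, each with at most $(p-1)nk/a+O(1)$ factors. Since $L$ is closed under fixing arguments, every factor is a scalar or has the required shape. Some product has nonzero sum. Discarding its scalar factors gives properties 1 and 2.

For property 3, consider the first batch that involves an index greater than $t$. If there is none, there is nothing to prove. The factors produced before this batch involve only indices at most $t$. This batch and the later ones involve at most $m+a$ indices $j\le t$. At most $b$ further indices are carried forward as arguments of $z$. The factors from the final expansion involve one index each. So $w=m+a+b$ works. ∎

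### 5.2. Proof of the upper bound in Theorem 5.1

**Reduction to a vector space.** Let $M_0$ be the common kernel of $L_1$. Every form in $L$ factors through $M/M_0$. Passing to this quotient lowers $v(S(f))$ by $n\ell(M_0)$. An admissible filtration of the quotient pulls back to one whose mass is larger by $\ell(M_0)$. We may therefore assume that $M_0=0$, that is, $L_1=\widehat M$.

Apply Lemma 3.1 to $L_2$, and let $V=K/J$, which is an $\mathbb F_p$-space. A form in $L$ vanishes when one argument lies in $J$ and another lies in $K$. So the forms of arity at least $2$, restricted to $K$, descend to $V$. Together with $V^*$ they make up a system $L'$ on $V$. We claim that
$$\tau(L)\ge\ell(J)+\tau(L').\tag{5}$$

Given an admissible filtration of $V$, let $M^t$ be the preimage of $V^t$ in $K$ for $0<t\le1$. To check admissibility for a form in $L$, fix all arguments outside $K$. If at most one argument remains, the total weight is at most $1$. Otherwise the required inequality is admissibility for a form in $L'$. This proves (5).

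**A bilinear form that detects $K$.** We use the theorem on noncommutative rank [FR, IQS] in the following form.

> Let $\mathcal B$ be a space of linear maps $W\to W'$ between finite-dimensional $\mathbb F_p$-spaces. Suppose that $\dim\mathcal B(U)\ge\dim U$ for every subspace $U\subseteq W$. Then, for some $h\ge1$, some $h\times h$ matrix with entries in $\mathcal B$ defines an injective map $W^h\to W'^h$.

Here $\mathcal B(U)$ is the sum of the images of $U$. The theorem is often stated for square matrices, with blow-ups taken over a large field. For our version, enlarge $W$ by a summand on which all maps are allowed, and represent a finite extension field by matrices over $\mathbb F_p$.

Let $\mathcal B$ be the group of maps $M/K\to\widehat J$ given by $y\mapsto T(\cdot,y)|_J$, for $T\in L_2$. If $U\supseteq K$ is a subgroup, then $U^\perp\subseteq J$. Maximality of $|J||K|$ gives
$$|\mathcal B(U/K)|=|J|/|U^\perp|\ge|U/K|.$$
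Apply the quoted theorem to the $p$-torsion subgroups of $M/K$ and $\widehat J$. A homomorphism of finite abelian $p$-groups that is injective on the $p$-torsion is injective. We obtain a form $B(x,y)=\sum_{i,j\le h}T_{ij}(x_i,y_j)$, with $T_{ij}\in L_2$, such that
$$B(J^h,y)=0\quad\Longrightarrow\quad y\in K^h.\tag{6}$$

**Construction.** Let $n$ be large; small $n$ are absorbed in the constant. Take $f_1,\dots,f_N$ and $w$ from Proposition 5.2 for $L'$. Lift each $f_i$ to a function $\tilde f_i\in L[n]$ in the same variables. For linear forms this is possible because characters of $K$ extend to $M$.

Put $t_i=w+ih$ and $C_i=\{t_i+1,\dots,t_i+h\}$, for all $i\ge1$ with $t_i+h\le n$. By property 3, at least $ih$ indices in $[1,t_i]$ never occur in a factor together with an index greater than $t_i$. So we can successively choose pairwise disjoint sets $A_i$, each consisting of $h$ such indices. Define
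$$g=\sum_iB(x_{A_i},x_{C_i})\in L[n],\qquad\Omega=\Bigl\{x\in M^n:x_j\in K\text{ for all }j\notin\bigcup_iC_i\Bigr\}.$$
The definition of $\Omega$ restricts at most $w+2h$ coordinates.

For $I\subseteq\{1,\dots,N\}$, put $F=g+\sum_{s\in I}\tilde f_s$. We claim that
$$\sum_{x\in\Omega}e(F(x))=\sum_{x\in K^n}e(F(x)).\tag{7}$$

Let $x\in\Omega\setminus K^n$, and let $i$ be least with $x_{C_i}\notin K^h$. Then $x_j\in K$ for all $j\le t_i$. Apart from $B(x_{A_i},x_{C_i})$, every term of $F$ that involves an index in $A_i$ involves only indices at most $t_i$. For the $\tilde f_s$ this holds by the choice of $A_i$. For the terms of $g$ it holds because $A_i$ can meet $C_{i'}$ only when $i'<i$.

Such terms have all their arguments in $K$, so they are unchanged when elements of $J$ are added to those arguments. Adding $y\in J^h$ to $x_{A_i}$ therefore changes $F$ by exactly $B(y,x_{C_i})$. This translation preserves $\Omega$ and the index $i$. By (6), the sum of $e(F)$ over these translates is zero. This proves (7).

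Taking the alternating sum of (7) over $I$ gives
$$\sum_{x\in\Omega}e(g)\prod_{s=1}^N\bigl(e(\tilde f_s)-1\bigr)=|J|^n\sum_{x\in V^n}e(g)\prod_{s=1}^N\bigl(\zeta^{f_s}-1\bigr).\tag{8}$$
Divide the last sum by $(\zeta-1)^N$ and reduce modulo the maximal ideal of $\mathcal O$. The result is $\sum_{V^n}f_1\cdots f_N\ne0$. By property 1 and (5), the valuation of (8) is therefore
$$n\ell(J)+\frac N{p-1}\le n\tau(L)+O(1).$$

On the other hand, the indicator function of $\Omega$ is an average of characters of $M^n$, and these lie in $L[n]$. So $|M|^{w+2h}$ times the left side of (8) is an integer combination of sums $S(f)$ with $f\in L[n]$. One of these sums has valuation at most $n\tau(L)+O(1)$. ∎

### 5.3. Proof of Theorem B

Let each $f_j$ range over a family of $B_j$-valued maps that is closed under adding constants. Let $\nu$ be the minimum of $v(S(\sum\chi_j\circ f_j))$ over all $f$ and $\chi$. Then
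$$\nu-\sum_j\ell(B_j)\le\min_fv(\#Z)\le\nu.\tag{9}$$
The first inequality follows from (2). The second holds because each exponential sum is an $\mathcal O$-linear combination of the fibre sizes of $(f_1,\dots,f_r)$, and every fibre is the zero set of a system in the family.

For $\chi\in\widehat R^{\,r}$, let $L^\chi$ be the system generated by the forms $\chi_j(a_0x_1a_1\cdots x_ka_k)$ with $k\le d_j$, together with their permutations. Up to additive constants, $L^\chi[n]$ consists exactly of the functions $\sum\chi_j\circ f_j$ with $\deg f_j\le d_j$.

Replacing each member of an admissible filtration by the two-sided ideal it generates preserves admissibility and does not lower the mass. For filtrations by ideals, admissibility is the condition in Theorem B, since shorter products can be padded with $I^0=R$. Thus $\tau(L^\chi)=\tau_\chi$. Theorem B now follows from Theorem 5.1 and (9). ∎

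## 6. Arbitrary functional degrees

Maps of functional degree at least $p$ need not be classical. We treat them by a theorem that uses no group structure.

Let $X$ be a finite nonempty set. Let $\mathcal F$ be a finite set of functions $X^k\to\mathcal O$ of various arities $k\ge1$. Assume that $\mathcal F$ is closed under fixing an argument when $k\ge2$, and that its unary members separate the points of $X$.

A *partition sum* in $n$ variables is the sum over $X^n$ of a finite, possibly empty, product of factors $F(x_{i_1},\dots,x_{i_k})$ with $F\in\mathcal F$. Let $\nu(n)$ be the least valuation of such a sum. Splitting a sum according to the value of its last variable shows that $\nu$ is nondecreasing.

Call an order $H$ on $X$ *admissible* if every $k$-ary member of $\mathcal F$ lies in $H^{\otimes k}$.

**Theorem 6.1.** The quantity $v(\operatorname{Tr}H)$ attains a maximum $\rho\in\mathbb Q$ on the admissible orders, and
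$$\rho n\le\nu(n)\le\rho n+O(1).$$

*Proof.* If $H$ is admissible, every summand of a partition sum lies in $H^{\otimes n}$. Hence $\nu(n)\ge n\,v(\operatorname{Tr}H)$.

*The maximum exists.* Let $H_0$ be the unital $\mathcal O$-algebra generated by the unary members of $\mathcal F$. They separate points, so $p^c\mathcal O^X\subseteq H_0$ for some integer $c\ge0$. Elements of an order are integral over $\mathcal O$. Thus every admissible order satisfies
$$p^c\mathcal O^X\subseteq H\subseteq\mathcal O^X,$$
and $\mathcal O^X$ itself is admissible.

Describe $H$ by the following data: a basis $h_1,\dots,h_m$, a matrix whose product with $(h_i(x))$ is $p^c$ times the identity, the structure constants of multiplication, and the coordinates of $1$ and of each $F\in\mathcal F$. These data are the solutions in $\mathcal O$ of finitely many polynomial equations. They therefore form an affinoid over a finite extension of $\mathbb Q_p$.

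The functions $\operatorname{Tr}h_i$ have no common zero. On the rational subdomain where $|\operatorname{Tr}h_i|$ is the largest of their absolute values, apply the maximum modulus principle [BGR, 6.2.1] to $1/\operatorname{Tr}h_i$. It follows that $\min_iv(\operatorname{Tr}h_i)$ attains a maximum $\rho$ at a $\overline{\mathbb Q}_p$-point. In particular, $\rho$ is rational.

*An optimal order has semistable reduction.* This step follows the nonarchimedean Kempf–Ness principle; compare [Bu]. Fix an optimal $H$, choose $\gamma\in\mathcal O$ with $v(\gamma)=\rho$, and put $t=\operatorname{Tr}/\gamma\in H^*$.

Let $u$ be the tuple of tensors on $H$ consisting of the members of $\mathcal F$, the unit and the multiplication. Put $E=H\otimes_{\mathcal O}\mathbb F$. The reduction $(\bar u,\bar t)$ lies in a $G$-module $U\oplus E^*$. We claim that its orbit closure does not meet $U\oplus0$.

Otherwise (I1) gives a basis of $E$, with integer weights $w_i$, in which the nonzero coordinates of $\bar u$ have nonnegative weight and those of $\bar t$ have positive weight. Lift it to a basis $(h_i)$ of $H$. Replace $h_i$ by $s^{-w_i}h_i$, where $s\in\mathcal O$ has small positive valuation. A coordinate of weight $\omega$ is then multiplied by $s^\omega$.

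The finitely many coordinates that lay in the maximal ideal stay there if $v(s)$ is small enough. Thus $u$ remains integral, and all coordinates of $t$ acquire positive valuation. The new basis spans an admissible order whose trace has larger valuation, a contradiction.

*Construction of partition sums.* By (I2), some invariant polynomial vanishes on $U\oplus0$ but not at $(\bar u,\bar t)$. Passing to a component, we may take it bihomogeneous of degree $(k,a)$ with $a\ge1$. Apply Lemma 4.1 to $\xi=\bar u^{\otimes k}\otimes\bar t^{\otimes a}$.

By (I3), the resulting map $\theta$ is a linear combination of contraction patterns. Lift the coefficients to $\mathcal O$, and insert $u$ and $t$. This gives an endomorphism $\Theta$ of $H^{\otimes b}$ whose reduction fixes $z\ne0$. So for every $j\ge1$, some matrix entry of $\Theta^j$ is a unit.

Expanding that entry, we find a complete contraction whose value is a unit. It is built from:

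- copies of members of $\mathcal F$, of the unit and of the multiplication;
- exactly $ja$ copies of $t$;
- $b$ elements of $H$ and $b$ elements of $H^*$.

Evaluate this contraction in the basis of delta functions on $X$. Each contracted index ranges over $X$, and each multiplication tensor forces its three indices to be equal. Regard each resulting class of indices as one variable.

An index that enters a multiplication tensor has a unique successor, namely the output index of that tensor. Hence each class contains at most one index with no successor. The $ja$ copies of $t$ therefore belong to different classes, and the number $n'$ of variables is at least $ja$.

The value of the contraction is $\gamma^{-ja}$ times a partition sum in $n'$ variables into which $2b$ extra unary factors have been inserted. Each extra factor lies in $p^{-c}\mathcal O^X\subseteq p^{-2c}H_0$. Expanding these factors gives
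$$\nu(ja)\le\nu(n')\le\rho ja+4bc.$$
Taking $j=\lceil n/a\rceil$ completes the proof. ∎

*Proof of Theorem C.* Fix $\chi$. Let $\mathcal F$ consist of the functions $e(\chi_j\circ f)$, where $1\le k\le d_j$ and $f:A^k\to B_j$ has functional degree at most $d_j$. This set is finite and closed under fixing arguments.

For $f:A^n\to B_j$ we have
$$f(x)=\sum_{I\subseteq\{1,\dots,n\}}\Bigl(\prod_{i\in I}\Delta_{x_i}\Bigr)f(0),$$
where $\Delta_{x_i}$ is the difference operator with step $x_i$ in the $i$-th coordinate. If $f$ has functional degree at most $d_j$, the terms with $|I|>d_j$ vanish. Each remaining term is a signed sum of compositions of $f$ with projections, so it also has functional degree at most $d_j$.

Conversely, substituting variables and taking sums do not raise functional degree. So, up to roots of unity, the partition sums of $\mathcal F$ are exactly the sums $S(\sum\chi_j\circ f_j)$.

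The set of unary members of $\mathcal F$ is invariant under translation. Hence the classes of points that they fail to separate are the cosets of a subgroup $A_0$. All members of $\mathcal F$ descend to $X=A/A_0$. By Theorem 6.1, the least valuation of these sums is $(\ell(A_0)+\rho)n+O(1)$.

An order on $A$ as in Theorem C is admissible for all of $\mathcal F$, since members of smaller arity arise by fixing arguments. It therefore gives the lower bound $n\,v(\operatorname{Tr}H)$, and so $\rho_\chi\le\ell(A_0)+\rho$. If $H$ is optimal on $X$, then $H+p^N\mathcal O^A$ is an order on $A$ that attains equality for large $N$. The formula for $\mu(n)$ now follows from (9).

Finally, for each rational $s$, the assertion $\rho_\chi=s$ is a first-order sentence about algebraically closed valued fields of characteristic $(0,p)$. This theory is decidable [Ro], so enumerating the rationals computes $\rho_\chi$. ∎

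## 7. Closed formulas

**Corollary 7.1.** Let $(R,\mathfrak m)$ be commutative, local and not a field, and let all $d_j\ge2$. Then
$$\sigma=\min_{\mathfrak a}\Bigl(\ell(\mathfrak a)+\tfrac12\kappa(R/\mathfrak a)\Bigr),$$
where $\mathfrak a$ ranges over the proper ideals for which the socle of $R/\mathfrak a$ has dimension at most $r$ over $R/\mathfrak m$.

If the socle of $R$ has dimension at most $r$, then $\sigma=\kappa(R)/2$. In particular, $\sigma=\ell(R)/2$ when $R$ is Gorenstein.

*Proof.* For $\chi\in\widehat R^{\,r}$, let $\mathfrak a$ be the largest ideal killed by all $\chi_j$. The $\chi_j$ generate the $R$-module $\widehat{R/\mathfrak a}$. By Matlis duality, the proper ideals that arise in this way are exactly those in the statement.

An admissible filtration satisfies $I^tI^{t'}\subseteq\mathfrak a$ for $t+t'>1$. So for almost all $t\in[0,1]$,
$$\ell(I^t)+\ell(I^{1-t})\le\max_{II'\subseteq\mathfrak a}\bigl(\ell(I)+\ell(I')\bigr)=2\ell(\mathfrak a)+\kappa(R/\mathfrak a).\tag{10}$$
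Integrating gives $\tau_\chi\le\ell(\mathfrak a)+\kappa(R/\mathfrak a)/2$.

If $\mathfrak a\subsetneq\mathfrak m$, the filtration given by (3) for $R/\mathfrak a$ pulls back to one that attains equality. If $\mathfrak a\supseteq\mathfrak m$, both sides are at least $\ell(\mathfrak m)$. This is the value at any ideal of colength $2$, so these cases affect neither minimum.

The maximum in (10) increases with $\mathfrak a$, so $\mathfrak a=0$ is optimal whenever it is allowed. For Gorenstein $R$, the socle has dimension $1$ and $|I||\operatorname{Ann}I|=|R|$ for every ideal $I$. ∎

**Corollary 7.2.** In Theorem C, let $r=1$ and $2\le d<p$. Let $A=\bigoplus_i\mathbb Z/p^{\alpha_i}$ with all $\alpha_i\ge1$, let $B_1$ have exponent $p^\beta>1$, and put $\gamma_i=\min(\alpha_i,\beta)$. Then
$$\mu(n)=n\Bigl(\ell(A)-\sum_{\gamma_i\ge2}\frac{\gamma_i}2-\sum_{\gamma_i=1}\Bigl(1-\frac1d\Bigr)\Bigr)+O(1).$$

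*Proof.* A map of functional degree $k<p$ is classical: subtract $1/k!$ times the diagonal of its $k$-fold difference, and use induction. We may take $\chi$ to be a projection onto a cyclic summand of order $p^\beta$, since any other $\chi$ gives a subfamily of functions. By (9) and Theorem 5.1, the rate is $\tau(L)$, where $L$ consists of all forms on $A$ of arity at most $d$ that are killed by $p^\beta$.

For the upper bound, first consider a single cyclic summand. The form $xy/p^{\gamma_i}$ bounds the mass by $\alpha_i-\gamma_i/2$, as in (10). If $\gamma_i=1$, the form $x_1\cdots x_d/p$ bounds it by $\alpha_i-1+1/d$. Exponential sums multiply over direct summands, so Theorem 5.1 bounds $\tau(L)$ by the sum of these numbers.

For the lower bound, let $g_i$ generate the $i$-th summand. If $\gamma_i=1$, give $g_i$ weight $1/d$ and its multiples by $p$ weight $1$. If $\gamma_i\ge2$, give $p^jg_i$ weight $0$, $\frac12$ or $1$ according as $2j$ is less than, equal to or greater than $\gamma_i-1$. This filtration has the required mass.

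Suppose $T(p^{j_1}g_{i_1},\dots,p^{j_k}g_{i_k})\ne0$. Then $\sum j_s\le\gamma-1$, where $\gamma=\min_s\gamma_{i_s}$. If $\gamma=1$, all the weights are at most $1/d$. If $\gamma\ge2$, each argument of positive weight has $2j_s\ge\gamma-1$, with strict inequality if its weight is $1$. In both cases the total weight is at most $1$, so the filtration is admissible. ∎

**A noncommutative example.** Let $R$ be the ring of upper triangular $2\times2$ matrices over $\mathbb F_p$, with radical $N$. Every nonzero ideal contains $N$. So the minimum in Theorem B is attained when $\chi_j(N)\ne0$ for some $j$ with $d_j=d$.

For each ideal $I$ of order $p^2$, one of $I^{d-1}N$ and $NI^{d-1}$ equals $N$. Hence the weights $a\ge b\ge c$ of an admissible filtration satisfy $a+(d-1)b\le1$, and its mass is at most $\max(1,3/d)$. The weights $(1,0,0)$ and $(1/d,1/d,1/d)$ are both admissible. Thus $\sigma=\max(1,3/d)$.

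## References

- [AM] E. Aichinger, J. Moosbauer, *Chevalley–Warning type results on abelian groups*, J. Algebra 569 (2021).
- [AS] A. Adolphson, S. Sperber, *p-adic estimates for exponential sums and the theorem of Chevalley–Warning*, Ann. Sci. École Norm. Sup. 20 (1987).
- [Ax] J. Ax, *Zeroes of polynomials over finite fields*, Amer. J. Math. 86 (1964).
- [BGR] S. Bosch, U. Güntzer, R. Remmert, *Non-Archimedean Analysis*, Springer, 1984.
- [Bu] J.-F. Burnol, *Remarques sur la stabilité en arithmétique*, Int. Math. Res. Not. (1992).
- [CD] A. Chermak, A. Delgado, *A measuring argument for finite groups*, Proc. Amer. Math. Soc. 107 (1989).
- [CS1] P. L. Clark, U. Schauz, *Functional degrees and arithmetic applications I: The set of functional degrees*, J. Algebra 608 (2022).
- [CS2] P. L. Clark, U. Schauz, *Functional degrees and arithmetic applications II: The group-theoretic prime Ax–Katz theorem*, arXiv:2305.01304.
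- [CS3] P. L. Clark, U. Schauz, *Functional degrees and arithmetic applications III: Beyond prime exponent*, Math. Proc. Cambridge Philos. Soc. 179 (2025).
- [CW] W. Cao, D. Wan, *Divisibility on point counting over finite Witt rings*, Finite Fields Appl. 91 (2023).
- [De] H. Derksen, *The G-stable rank for tensors*, arXiv:2002.08435.
- [DP] C. De Concini, C. Procesi, *A characteristic free approach to invariant theory*, Adv. Math. 21 (1976).
- [FR] M. Fortin, C. Reutenauer, *Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank*, Sém. Lothar. Combin. 52 (2004).
- [Gr] D. J. Grynkiewicz, *A generalization of the Chevalley–Warning and Ax–Katz theorems with a view towards combinatorial number theory*, Combinatorica 43 (2023).
- [Ha] W. J. Haboush, *Reductive groups are geometrically reductive*, Ann. of Math. 102 (1975).
- [IQS] G. Ivanyos, Y. Qiao, K. V. Subrahmanyam, *Non-commutative Edmonds' problem and matrix semi-invariants*, Comput. Complexity 26 (2017).
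- [Jam] G. D. James, *The Representation Theory of the Symmetric Groups*, Lecture Notes in Math. 682, Springer, 1978.
- [Jan] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., Amer. Math. Soc., 2003.
- [KaD] D. J. Katz, *Point count divisibility for algebraic sets over $\mathbb Z/p^\ell\mathbb Z$ and other finite principal rings*, Proc. Amer. Math. Soc. 137 (2009).
- [KaN] N. M. Katz, *On a theorem of Ax*, Amer. J. Math. 93 (1971).
- [Ke] G. R. Kempf, *Instability in invariant theory*, Ann. of Math. 108 (1978).
- [MR] M. Marshall, G. Ramage, *Zeros of polynomials over finite principal ideal rings*, Proc. Amer. Math. Soc. 49 (1975).
- [Ro] A. Robinson, *Complete Theories*, North-Holland, 1956.
- [Wi] R. M. Wilson, *A lemma on polynomials modulo $p^m$ and applications to coding theory*, Discrete Math. 306 (2006).
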